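\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\sK}{\mathsf K}
\newcommand{\bm}{\mathbf m}
\newcommand{\eps}{\varepsilon}

\title{Slater determinants on klt pairs, and a probabilistic\\ Yau--Tian--Donaldson correspondence for cscK metrics}
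\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the existence of a constant scalar curvature K\"ahler (cscK) metric on a polarized manifold $(X,L)$ is decided by log canonical thresholds of explicit log Calabi--Yau structures on the powers $X^N$, given by quotients of Slater determinants. These thresholds converge to the coercivity threshold of the K-energy. When it is positive, random points drawn from the associated algebraic volume forms converge to the volume form of the cscK metric. Automorphisms are allowed.

For log Fano pairs we prove conjectures of Andreasson, Berman and Svensson: K-polystability is equivalent to uniform Gibbs polystability, and the canonical point processes with vanishing moment converge to a K\"ahler--Einstein volume form.

Both results come from a comparison between Slater determinants and pluricomplex energy on klt pairs, which is uniform over all levels of entropy.
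\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background.}
On a Fano variety, the K\"ahler--Einstein (KE) problem can be read off from log canonical thresholds. The delta invariant of \cite{FO18,BlJ20} is a limit of such thresholds, and it equals an optimal Moser--Trudinger exponent. This equality is due to Zhang for polarized manifolds \cite{Zh24}. Darvas and Zhang recently obtained it on all compact K\"ahler klt pairs, from their Demailly--Koll\'ar continuity theorem \cite{DZ26}.

The delta invariant originated in Berman's probabilistic approach to KE metrics \cite{Be17,Be18,Be22}. There, a power of the Slater determinant of $\pm kK_X$ defines a volume form on $X^N$, and one samples $N$ points from it. When $K_X$ is ample, Berman proved that the points equidistribute to the KE volume form. He conjectured the same for K-stable Fano manifolds, and proved it for log Fano curves \cite{Be21b}; see also \cite[\S2.3]{XZ26}. Andreasson, Berman and Svensson \cite{ABS25} extended the conjectures to the case of a nontrivial automorphism group.

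For the cscK problem with an arbitrary polarization, Yau--Tian--Donaldson (YTD) correspondences are now known \cite{BJ25,DZ25,Tr26}. They test an inequality on all degenerations of $(X,L)$. Criteria by log canonical thresholds, such as those of \cite{Zh24,Ao24}, have only given sufficient conditions, and we know of no earlier probabilistic construction of general cscK metrics.

In this paper we give a threshold criterion that is necessary and sufficient, together with such a construction. We also prove the uniform form of the conjectures of \cite{ABS25}.

\paragraph{Slater determinants and pluricomplex energy on klt pairs.}
Let $(X,\Delta)$ be a connected projective klt pair of dimension $n\ge1$, where $\Delta\ge 0$ is a $\mathbb Q$-divisor. Let $\nu$ be the adapted measure of a smooth metric on $K_X+\Delta$, scaled to have mass one (see \cite[\S1]{DZ26}). On a manifold with $\Delta=0$ this is a smooth volume form. We write $\cP(X)$ for the space of probability measures, $\dist$ for a metric defining its weak topology, and $\Ent(\mu)\in[0,\infty]$ for the entropy relative to $\nu$. The empirical measure of $x\in X^N$ is $\mu_x=\frac1N\sum_i\delta_{x_i}$.

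Let $L$ be an ample $\mathbb Q$-line bundle with a smooth metric whose curvature $\omega$ is K\"ahler. Put $V=L^n$ and $\omega_u=\omega+dd^cu$. The Monge--Amp\`ere energy and the pluricomplex energy \cite{BBGZ13} are
\[
I_\omega(u)=\frac1{(n+1)V}\sum_{j=0}^n\int_Xu\,\omega_u^j\wedge\omega^{n-j},\qquad
E(\mu)=\sup_{u\in\PSH_\omega\cap L^\infty}\Big(I_\omega(u)-\int_Xu\,d\mu\Big).
\]
In Aubin's notation, $E(\omega_u^n/V)=(I-J)(u)$.

Suppose that $kL$ is a line bundle. Let $s_1,\dots,s_d$ be an $L^2(\nu)$-orthonormal basis of $H^0(X,kL)$, and let $\det S(x_1,\dots,x_d)=\det(s_i(x_j))$ be the Slater determinant. For $N\ge d$ we average over the subsets $J\subset\{1,\dots,N\}$ with $d$ elements, and define a function and a divisor on $X^N$:
\begin{equation}\label{eq:Ek}
\begin{aligned}
E_k(x)&=-\frac1{kd}\binom Nd^{-1}\sum_J\log|\det S(x_J)|^2,\\
D_k(L)&=\frac N{kd}\binom Nd^{-1}\sum_J\operatorname{div}\det S(x_J).
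\end{aligned}
\end{equation}
The effective $\mathbb Q$-divisor $D_k(L)\sim_{\mathbb Q}L^{\boxtimes N}$ does not depend on the metric or the basis.

The averaging lets us treat several polarizations at once. Fix $L_1,\dots,L_r$ as above, with energies $E_a$ and $E_{k,a}$. Let $k$ run over the positive multiples of a rational number that makes all of them line bundles, and set $N=\max_ah^0(kL_a)$. We call $x\in X^N$ an \emph{$(\eps,b)$-sample} of $\mu$ if
\[
\dist(\mu_x,\mu)\le\eps\qquad\text{and}\qquad|E_{k,a}(x)-E_a(\mu)|\le\eps(1+b),\quad a=1,\dots,r.
\]

\begin{theorem}\label{thm:compare}
For every $\eps>0$ there is $k_0$ such that the following hold for all $k\ge k_0$ and all $b\ge0$.
\begin{enumerate}
\item[(i)] Every Borel set $A\subset X^N$ with $\nu^{\otimes N}(A)\ge e^{-Nb}$ contains an $(\eps,b)$-sample of some $\mu\in\cP(X)$ with $\Ent(\mu)\le(1+\eps)b$.
\item[(ii)] If $\Ent(\mu)\le b$, then the $(\eps,b)$-samples of $\mu$ form a set of $\nu^{\otimes N}$-measure at least $e^{-N(b+\eps(1+b))}$.
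\end{enumerate}
\end{theorem}

Since $k_0$ is independent of $b$, we may let $b\to\infty$ at fixed $k$, and so detect log canonical thresholds. Since the estimates are two-sided and involve a single measure $\mu$, they apply to differences of energies and are compatible with constraints on $\mu_x$.

The main difficulty is to bound $E_k$ from above. We first prove that the very small singular values of the matrix $(s_i(x_j))$ are negligible. This uses Demailly--Koll\'ar continuity \cite{DZ26} and Demailly's approximation \cite{De92} at a level independent of $k$. One step is modelled on the splitting into compressible and incompressible vectors of Rudelson--Vershynin \cite{RV08}. We then replace the points, one at a time, by those of a determinantal process. This is Lindeberg's method, used for exchangeable variables in \cite{Ch06}. The measure $\mu$ is found by conditioning on a few points, as in \cite{RT12}.

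\paragraph{Applications to cscK metrics.}
Let $(X,L)$ be a polarized manifold and let $G=\Aut_0(X,L)\subset\Aut(X)$. If $c_1(L)$ contains a cscK metric, then $G$ is reductive and the Futaki character vanishes. We assume these two classical conditions, which are empty when $G$ is trivial.

We view the K-energy $\cM$ as a function of $\mu=\omega_u^n/V$, extended to the measures of finite entropy. Its coercivity threshold is
\begin{equation}\label{eq:sigma}
\sigma(X,L)=\sup\Big\{\sigma\in\mathbb R:\ \cM(\mu)-\sigma\inf_{g\in G}E(g_*\mu)\text{ is bounded below}\Big\}.
\end{equation}

Take $\omega$ and $\nu$ invariant under a maximal compact subgroup $\sK\subset G$. Let $\bm:X\to\mathfrak k^*$ be the moment map with $\int\bm\,\omega^n=0$, and set
\[
\cP_0=\Big\{\mu\in\cP(X):\int_X\bm\,d\mu=0\Big\}.
\]
This normalization comes from a $\mathbb Q$-linearization of $L$. Let $X^N_{ss}$ be the corresponding GIT semistable locus of the diagonal action.

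For small rational $t>0$, the bundle $L+tK_X$ is ample. With $N=\max\{h^0(kL),h^0(k(L+tK_X))\}$, define
\begin{equation}\label{eq:B}
B_{k,t}=\frac{D_k(L)-D_k(L+tK_X)}t\ \sim_{\mathbb Q}\ -K_{X^N},
\end{equation}
\[
\sigma_{k,t}=\sup\big\{\sigma\in\mathbb R:\ (X^N,\,B_{k,t}+\sigma D_k(L))\text{ is klt along }X^N_{ss}\big\}.
\]
Here klt pairs may have negative coefficients. Thus $\sigma_{k,t}$ is the log canonical threshold of one explicit divisor with respect to a log Calabi--Yau pair.

\begin{theorem}\label{thm:ytd}
Let $(X,L)$ be as above. The limit $\lim_k\sigma_{k,t}$ exists for small $t$, and
\[
\lim_{t\to0}\lim_{k\to\infty}\sigma_{k,t}=\sigma(X,L).
\]
The class $c_1(L)$ contains a cscK metric if and only if this number is positive.
\end{theorem}

The definition \eqref{eq:B} is suggested by work of Dervan--Legendre \cite{DL23} and Boucksom--Jonsson \cite{BJ23}, which expresses the energy part of $\cM$ as a derivative of $E$ in the direction $K_X$. Products of Slater determinants of several line bundles, with exponents of one sign, appear in the study of coupled KE metrics by Aoi--Nakamura \cite{AN26}.

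Up to a constant, there is a unique multivalued meromorphic top form on $X^N$ with divisor $-B_{k,t}$. Its squared modulus is a measure $\Omega_{k,t}$, whose density is a quotient of powers of Slater determinants. As in \cite{ABS25}, we break the symmetry by passing to the Gelfand--Leray measure $\Omega^0_{k,t}$ that it induces on the regular part of $\{\sum_i\bm(x_i)=0\}$. If $G$ is trivial, then $\Omega^0_{k,t}=\Omega_{k,t}$, and no metric enters the construction.

\begin{theorem}\label{thm:sampling}
Suppose that $c_1(L)$ contains a cscK metric. Then exactly one such metric has its normalized volume form $\mu_{\rm csc}$ in $\cP_0$. For small $t$ and $k\ge k_0(t)$, the measure $\Omega^0_{k,t}$ has finite positive mass, so it defines a probability measure $P_{k,t}$. For every $\eps>0$ there is $c>0$ such that, for all sufficiently small $t$,
\[
\limsup_{k\to\infty}\frac1N\log P_{k,t}\big\{\dist(\mu_x,\mu_{\rm csc})\ge\eps\big\}\le-c.
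\]
\end{theorem}

In particular $\mu_x\to\mu_{\rm csc}$ in probability when $k\to\infty$ and $t\to0$ slowly enough. The volume form determines the metric, by Calabi's uniqueness theorem.

\paragraph{Applications to Gibbs polystability.}
Now let $(X,\Delta)$ be a log Fano pair, possibly singular, with $L=-(K_X+\Delta)$ and $N=h^0(kL)$. Assume that $G=\Aut_0(X,\Delta)$ is reductive. No parameter $t$ is needed here. Choose a $\sK$-invariant metric on $L$ with K\"ahler curvature, and let $\nu$ be its adapted probability measure. Then $\cM=\Ent-E$, and $\Omega_k=e^{NE_k}\nu^{\otimes N}$ is Berman's canonical measure. Let $\Omega_k^0$ be the measure it induces on the zero level of the moment map.

Write $\Delta_N$ for the divisor induced by $\Delta$ on $X^N$. Following \cite{ABS25}, set
\[
\gamma_k=\operatorname{lct}(X^N,\Delta_N;D_k(L)),\qquad\gamma_k^{\rm PS}=\operatorname{lct}(X^N_{ss},\Delta_N;D_k(L)).
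\]
The pair is \emph{uniformly Gibbs polystable} if $\liminf\gamma_k\ge1$ and $\liminf\gamma_k^{\rm PS}>1$. The analytic polystability threshold $\delta^A_{\rm PS}$ is one plus the right side of \eqref{eq:sigma}. The linearization used in \cite{ABS25} is the canonical one. It agrees with ours when the Futaki character vanishes, which is the only case that occurs below.

\begin{theorem}\label{thm:fano}
Let $(X,\Delta)$ be a log Fano pair with $G$ reductive.
\begin{enumerate}
\item[(i)] If the Futaki character vanishes, then $\lim_k\gamma_k^{\rm PS}=\delta^A_{\rm PS}$.
\item[(ii)] The pair is K-polystable if and only if it is uniformly Gibbs polystable.
\item[(iii)] In that case $-\frac1N\log\Omega_k^0(X^N)\to\inf\cM$. Under the normalization of $\Omega_k^0$, the measures $\mu_x$ satisfy a large deviation principle on $\cP_0$ with speed $N$ and rate $\cM-\inf\cM$. They converge in probability to the unique KE volume form in $\cP_0$.
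\end{enumerate}
\end{theorem}

These statements were conjectured in \cite[\S1]{ABS25} for smooth $X$. That paper treats the thresholds of curves, and bounds a modification of $\gamma_k^{\rm PS}$ from above on Fano manifolds. For trivial $G$ the statements reduce to Berman's predictions. We do not decide whether the word ``uniformly'' can be dropped from (ii).

\section{Pluripotential and probabilistic preliminaries}

Until Section~\ref{sec:compare} we work with one polarization $L$. After rescaling, $L$ is a line bundle and $k\in\mathbb N$. We write $R_k=H^0(X,kL)$, $d=\dim R_k$, $\mu_0=\omega^n/V$ and $[j]=\{1,\dots,j\}$. Constants $c,C>0$ may change from line to line. Neither they nor the meaning of ``$k$ large'' depend on the measures under discussion or on $b$.

Fix a projective log resolution $\pi:Y\to X$ and a smooth volume form $dV$ on $Y$. By the klt condition, $\nu$ lifts to a measure whose density is positive almost everywhere and lies in $L^{p_0}(dV)$ for some $p_0>1$. Our random points almost surely lie where $\pi$ is an isomorphism, and we regard them as points of $Y$ when convenient.

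\subsection{Entropy and energy}

Let $P$ be a probability measure on $X^N$, and let $\Ent(P)$ be its entropy relative to $\nu^{\otimes N}$. We use the standard inequalities
\begin{equation}\label{eq:entropy}
\int f\,dP\le\Ent(P)+\log\int e^fd\nu^{\otimes N},\qquad P(A)\log\frac1{\nu^{\otimes N}(A)}\le\Ent(P)+\log2.
\end{equation}

Suppose that $P$ is symmetric and $\Ent(P)\le Nb$. Let $\alpha_j$ be the conditional law of $x_j$ given $x_1,\dots,x_{j-1}$, and put $e_j=\EE\Ent(\alpha_j)$. The chain rule gives $\sum e_j=\Ent(P)$. By symmetry and convexity, $e_j$ increases with $j$. Hence every $j$-point marginal has entropy at most $jb$, and
\begin{equation}\label{eq:ej}
e_j\le\frac{\Ent(P)}{N-j+1}.
\end{equation}
Applying \eqref{eq:entropy} to $\alpha_j$, we see that
\begin{equation}\label{eq:cond}
\int e^{f(x_1,\dots,x_{j-1},\cdot)}d\nu\le C\ \text{ always}\quad\Longrightarrow\quad\EE f(x_1,\dots,x_j)\le e_j+\log C.
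\end{equation}

The uniform Skoda estimate says that $\int e^{c(\sup u-u)}d\nu\le C$ for $u\in\PSH_\omega$. Therefore
\begin{equation}\label{eq:skoda}
\int(\sup u-u)\,d\mu\le C(1+\Ent\mu),\qquad0\le E(\mu)\le C(1+\Ent\mu).
\end{equation}
From the definition of $E$ we then get
\begin{equation}\label{eq:mix}
|E((1-\eps)\mu+\eps\mu')-E(\mu)|\le C\eps(1+\Ent\mu+\Ent\mu').
\end{equation}
The sets $\{\Ent\le b\}$ are weakly compact, and $E$ is continuous on them \cite[Theorem~2.17]{BBEGZ19}.

\begin{lemma}\label{lem:DK}
For every $\ell>0$ there is $\eta>0$ such that $\int e^{-\ell v}d\nu\le2$ whenever $v\in\PSH_\omega$, $v\le0$ and $\mu_0\{v<-\eta\}\le\eta$.
\end{lemma}

\begin{proof}
Suppose that $v_j$ satisfies the hypotheses with $\eta_j\to0$. By Hartogs compactness, $v_j\to0$ in $L^1$. Demailly--Koll\'ar continuity on klt pairs \cite[Theorem~1.1]{DZ26} states that $e^{-\ell v_j}\to e^{-\ell v}$ in $L^1(\nu)$ if $v_j\to v$ in $L^1$ and $e^{-\ell v}\in L^1(\nu)$. Hence $\int e^{-\ell v_j}d\nu\to1$.
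\end{proof}

\subsection{Demailly approximation at a fixed level}

Fix a sufficiently positive Hermitian line bundle $L'$ on $Y$, and an integer $q_0\ge p_0/(p_0-1)$. For an integer $\ell\ge2$, let $\mathcal F_\ell=H^0(Y,q_0\ell\pi^*L+L')$. For $u\in\PSH_\omega$ put
\[
\cA_\ell u=\frac1{q_0\ell}\log\Big(C_0\sum_j|f_j|^2\Big).
\]
Here $(f_j)$ is an orthonormal basis of the sections in $\mathcal F_\ell$ for which the squared norm $\int|f|^2e^{-q_0\ell u}dV$ is finite. By the Ohsawa--Takegoshi theorem, as in \cite{De92}, we can choose $C_0$ independent of $\ell$ and $u$ so that $\cA_\ell u\ge u$. The extremal property of Bergman kernels shows that $\cA_\ell$ is increasing and commutes with adding constants. Since $\int e^{q_0\ell(\cA_\ell u-u)}dV\le C_0\dim\mathcal F_\ell$, H\"older's inequality gives
\begin{equation}\label{eq:dem}
\int e^{\ell(\cA_\ell u-u)}d\nu\le C\ell^n.
\end{equation}

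Let $\|\alpha-\beta\|_\ell$ be the supremum of $|\alpha\{\psi>0\}-\beta\{\psi>0\}|$, over all $\psi$ in the real span of $1$ and the functions $|f|^2$ with $f\in\mathcal F_\ell$. A countable dense set of $\psi$ gives the same supremum.

\begin{lemma}\label{lem:VC}
There are constants $C_\ell$ and $\eps_\ell$, with $\eps_\ell\to0$ as $\ell\to\infty$, such that the following hold.
\begin{enumerate}
\item[(i)] If $u\in\PSH_\omega$ and $|u|\le M$ with $M\ge1$, then for probability measures $\alpha,\beta$,
\[
\int u\,d\beta-\int u\,d\alpha\le C_\ell M\|\alpha-\beta\|_\ell+\eps_\ell(1+\Ent\alpha).
\]
\item[(ii)] If $(z,z')\in X^p\times X^p$ has a symmetric law on $X^{2p}$ and $p\ge2$, then
\[
\EE\|\mu_z-\mu_{z'}\|_\ell\le C_\ell\sqrt{(\log p)/p}.
\]
The same bound holds for $\EE\|\mu_z-\mu\|_\ell$ if $z$ has law $\mu^{\otimes p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The left side in (i) is at most $\int\cA_\ell u\,d(\beta-\alpha)+\int(\cA_\ell u-u)\,d\alpha$. We have $-M\le\cA_\ell u\le M+C_\ell$, so the layer cake formula bounds the first term. The second is bounded by \eqref{eq:entropy} and \eqref{eq:dem}.

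Part (ii) is the Vapnik--Chervonenkis inequality \cite{VC71}. As $\psi$ ranges over a finite dimensional space, the sets $\{\psi>0\}$ cut out at most $p^{C_\ell}$ subsets of any $2p$ points. Swapping each pair $z_i,z_i'$ independently with probability $1/2$ preserves the law. Hoeffding's inequality for these swaps and a union bound give the estimate. The last assertion follows from Jensen's inequality.
\end{proof}

In the next lemma, $u$ is allowed to depend on the points $x_i$.

\begin{lemma}\label{lem:net}
For every $\ell$ there is $C_\ell$ with the following property. For each $j$ there is a Borel function $W_j\ge0$ on $X^j$, with $\int e^{W_j}d\nu^{\otimes j}\le2$, such that
\[
\sum_{i=1}^j\min\{-\cA_\ell u(x_i),t\}\le C_\ell\,(W_j(x)+j+t)
\]
for all $x\in X^j$, all $t\ge0$ and all $u\in\PSH_\omega$ with $\sup u\ge-1$.
\end{lemma}

\begin{proof}
We may assume $t\in\mathbb Z_{\ge0}$. Let $\Sigma$ be the unit sphere of $\mathcal F_\ell$ for the sup norm. Since $\sup\cA_\ell u\ge-1$, normalizing the largest $f_j$ gives $f\in\Sigma$ with $-\cA_\ell u\le-\log|f|^2+C_\ell$.

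Choose an $e^{-t}$-net $\Sigma_t\subset\Sigma$ with at most $e^{C_\ell(1+t)}$ elements. If $f'\in\Sigma_t$ is within $e^{-t}$ of $f$, then
\[
\min\{-\log|f|^2,t\}\le-\log|f'|^2+\log4.
\]
By Skoda's estimate there are $c_\ell,C_\ell'>0$ with $\int|f'|^{-2c_\ell}d\nu\le C_\ell'$ for all $f'\in\Sigma$. Define $W_j$ by
\[
e^{W_j(x)}=1+\sum_{t\ge0}\frac{2^{-t-1}}{\#\Sigma_t}\sum_{f'\in\Sigma_t}\ \prod_{i=1}^j\frac{|f'(x_i)|^{-2c_\ell}}{C_\ell'}.
\]
Its integral is at most $2$. Keeping a single term of the sum gives the inequality.
\end{proof}

\subsection{Reference norms on the spaces of sections}

Choose $a$ so that $jL$ is very ample for all $j\ge a$, and fix Hermitian products on $R_a,\dots,R_{2a-1}$. \emph{Until the end of Section~\ref{sec:quant}, the metric on $L$ is the $a$-th root of the Fubini--Study metric of $R_a$.}

Write $k=qa+a'$ with $a\le a'<2a$. For large $k$, the multiplication map $R_a^{\otimes q}\otimes R_{a'}\to R_k$ is onto. We give $R_k$ the quotient norm $\|\cdot\|$. Let $S(x)\in R_k$ represent evaluation at $x$ in a unit frame, so that $|s(x)|=|\langle s,S(x)\rangle|$. Identifying $R_k$ with the orthogonal complement of the kernel, we have
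\[
S(x)=S_a(x)^{\otimes q}\otimes S_{a'}(x),\qquad\|S_a(x)\|=1,
\]
where $S_a,S_{a'}$ are the evaluation vectors of $R_a,R_{a'}$. After scaling the products on $R_{a+1},\dots,R_{2a-1}$, this gives
\begin{equation}\label{eq:S}
c\le\|S\|^2\le1,\qquad\omega+\tfrac1kdd^c\log\|S\|^2\ge(1-C/k)\,\omega.
\end{equation}

Statements of the following kind are well known; for (i) compare \cite{Zha95}. We include a proof because $X$ may be singular.

\begin{lemma}\label{lem:norms}
As $k\to\infty$, the following hold.
\begin{enumerate}
\item[(i)] The norm $\|\cdot\|$, the sup norm and the $L^2(\nu)$ norm on $R_k$ agree up to factors $e^{o(k)}$.
\item[(ii)] The operator $\Pi=\int\pr_{\mathbb CS(x)}d\mu_0(x)$ satisfies $\Pi-d^{-1}\mathrm{Id}\to0$ in trace norm.
\item[(iii)] If $\mathcal B_0$ is the Bergman function of the $L^2(\nu)$ norm, then $d^{-1}\mathcal B_0\,\nu\to\mu_0$ in total variation.
\end{enumerate}
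\end{lemma}

\begin{proof}
(i) Clearly $\|s\|_{L^2(\nu)}\le\sup|s|\le\|s\|$. If $\sup|s_k|=1$, then a subsequence of $\frac1k\log|s_k|^2$ converges in $\nu$-measure to some $u\in\PSH_\omega$ with $\sup u=0$. Since $\nu\{u>-\eps\}>0$ for every $\eps>0$, we get $\|s_k\|_{L^2(\nu)}\ge e^{-o(k)}$.

Let $\widehat X\subset R_a^*\oplus R_{a'}^*$ be the reduced affine bicone over $X$, and let $\mathbb B$ be the product of the unit balls. A section $s$ defines a function on $\widehat X$ of bidegree $(q,1)$, bounded by $C\sup|s|$ on $\widehat X\cap\mathbb B$. Fix $\rho<1$. By Cartan's Theorem B and the open mapping theorem, this function has a holomorphic extension to $\mathbb B$ bounded by $C_\rho\sup|s|$ on $\rho\mathbb B$. The component of bidegree $(q,1)$ is a tensor lifting $s$, and it is bounded by $C_\rho\rho^{-q-1}\sup|s|$ on $\mathbb B$. Its Hermitian norm exceeds this bound by at most a polynomial factor in $q$. Let $\rho\to1$.

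(ii) Put $\Theta(x,y)=|\langle S(x),S(y)\rangle|^2/(\|S(x)\|^2\|S(y)\|^2)$. In unitary affine coordinates $z$ on $\mathbb P(R_a^*)$ centered at $x$, this is $(1+|z|^2)^{-q}$ times a continuous factor that is at most $1$ and equals $1$ at $x$. Recall that $d\sim Vk^n/n!$. If $x\in X_{\rm reg}$ and $f\in L^1(\mu_0)$ is continuous at $x$, Laplace's method gives
\begin{equation}\label{eq:laplace}
d\int\Theta(x,y)f(y)\,d\mu_0(y)\to f(x).
\end{equation}
Balls of radius $\rho$ have $\mu_0$-mass at most $C\rho^{2n}$, by Lelong's monotonicity. So for $f=1$ the left side is bounded uniformly in $x$ and $k$. Dominated convergence gives $d\tr\Pi^2\to1$. Since $\tr\Pi=1$, the square of the trace norm of $\Pi-d^{-1}\mathrm{Id}$ is at most $d\tr\Pi^2-1$.

(iii) Testing the extremal property of $\mathcal B_0$ on the section $S(x)$ gives
\[
\mathcal B_0(x)\ge\|S(x)\|^2\Big/\int\Theta(x,y)\|S(y)\|^2d\nu(y).
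\]
Only finitely many functions $\|S\|^2$ occur as $k$ varies. By \eqref{eq:laplace}, the density of $d^{-1}\mathcal B_0\nu$ with respect to $\mu_0$ has lower limit at least $1$ almost everywhere. Both measures have mass one, and the claim follows.
\end{proof}

Until the end of Section~\ref{sec:quant} we form $\det S$ with a basis orthonormal for $\|\cdot\|$. By (i), this changes $E_k$ by a constant tending to zero. For a nonzero subspace $W\subset R_k$, set
\[
\phi_W=\tfrac1k\log\|\pr_WS\|^2\in\PSH_\omega.
\]
Then $\phi_W\le0$, and (i) gives $\sup\phi_W\ge-1$ for large $k$.

\begin{corollary}\label{cor:codim}
For every $\ell$ there is $\eta>0$ such that, for large $k$, every subspace $W$ of codimension at most $\eta d$ satisfies $\int e^{-\ell\phi_W}d\nu\le2$.
\end{corollary}

\begin{proof}
We have $\int\|\pr_{W^\perp}S\|^2/\|S\|^2\,d\mu_0=\tr(\Pi\pr_{W^\perp})\le2\eta$ for large $k$. By Markov's inequality and \eqref{eq:S}, $\phi_W\ge-C/k$ outside a set of $\mu_0$-measure $4\eta$. Now apply Lemma~\ref{lem:DK}.
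\end{proof}

\section{Small singular values of evaluation matrices}

Let $x\in X^d$ satisfy $\det S(x)\ne0$. For $J\subset[d]$, let $\Gamma_J$ be the Gram matrix of the vectors $S(x_i)$, $i\in J$. For $M\ge0$ put
\[
H(J)=-\tfrac1k\log\det\Gamma_J,\qquad H_M(J)=-\tfrac1k\log\det(e^{-kM}+\Gamma_J),\qquad\Lambda(J)=\tfrac1k\log\|\Gamma_J^{-1}\|.
\]
We omit $J$ when $J=[d]$. Thus $H=-\frac1k\log|\det S|^2\ge H_M\ge-d$. The aim of this section is the following estimate.

\begin{proposition}\label{prop:trunc}
For every $\eps>0$ there is $T\ge1$ such that, for large $k$ and all $b\ge1$,
\[
\nu^{\otimes d}\{H>H_{Tb}+\eps db\}\le e^{-db}.
\]
\end{proposition}

For $J\ne[d]$, write $\phi_J=\phi_W$, where $W$ is the space of sections vanishing at $x_i$ for all $i\in J$. Then $e^{k\phi_J(y)}$ is the squared distance from $S(y)$ to the span of these $S(x_i)$. For $i\in J$ we therefore have
\[
h_i(J):=-\phi_{J\setminus i}(x_i)=H(J)-H(J\setminus i)=\tfrac1k\log(\Gamma_J^{-1})_{ii}.
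\]
The function $\Lambda(J)$ increases with $J$, and $0\le h_i(J)\le\Lambda(J)$.

In the next three lemmas, $P$ is a symmetric probability measure on $X^d$ with $\Ent(P)\le db$, where $b\ge1$. Skoda's estimate and \eqref{eq:cond} give $\EE h_j([j])\le C(1+e_j)$. Since $\Gamma_{[d]}\le d$, we have $\Lambda\le H+\frac dk\log d$. Hence
\begin{equation}\label{eq:crude}
\EE\Lambda\le Cdb.
\end{equation}
For $0<\eta<1/2$ we write $m=m(\eta)=\lceil(1-\eta)d\rceil$.

\subsection{The first $m$ points}

\begin{lemma}\label{lem:bulk}
Given $\eps$ and $\eta$, there is $T$ such that the following holds for large $k$. There are functions $M_*,U\ge0$ with $\EE M_*\le Tb$ and $\EE U\le\eps db$, such that
\[
\Lambda([m])\le M_*+U,\qquad H([m])\le H_M([m])+U\quad\text{for all }M\ge M_*.
\]
\end{lemma}

\begin{proof}
Take $\ell\ge6/\eps$, and let $\eta'<1/4$ be given by Corollary~\ref{cor:codim}. Put $q=\lfloor\eta'd\rfloor$ and
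\[
M_*=\frac1q\sum_{i\le m}h_i([m]),\qquad U=\max_{|J|=q}H(J)+\frac dk\log(3d^2).
\]
By symmetry and \eqref{eq:ej}, $\EE M_*\le C\frac dq(1+e_m)\le Tb$. Integrating one variable at a time gives $\int e^{\ell H(J)}d\nu^{\otimes d}\le2^q$ when $|J|=q$. There are at most $2^d$ such sets, so \eqref{eq:entropy} gives $\EE\max_JH(J)\le(db+d\log4)/\ell$. Thus $\EE U\le\eps db$ for large $k$.

Let $J_0\subset[m]$ consist of $q$ indices with the largest values of $h_i([m])$. The other indices satisfy $h_i([m])\le M_*$. So if $v=\sum_{i\le m}c_iS(x_i)$, then $|c_i|\le e^{kM_*/2}\|v\|$ for $i\notin J_0$. By the triangle inequality,
\[
\Big\|\sum_{i\in J_0}c_iS(x_i)\Big\|\le de^{kM_*/2}\|v\|.
\]
Consequently the matrix $\Gamma'=\Gamma_{J_0}\oplus\mathrm{Id}$ satisfies $\Gamma'\le2d^2e^{kM_*}\Gamma_{[m]}$. Also $\Gamma'\le d$. For $M\ge M_*$ we get $1+e^{-kM}\Gamma_{[m]}^{-1}\le3d^2\,\Gamma'^{-1}$, and hence
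\[
H([m])-H_M([m])=\tfrac1k\log\det\big(1+e^{-kM}\Gamma_{[m]}^{-1}\big)\le U.
\]
For $M=M_*$, the middle expression is at least $\Lambda([m])-M_*$.
\end{proof}

\subsection{The least singular value}

\begin{lemma}\label{lem:least}
For every $\eps>0$ we have $\EE\Lambda\le\eps db$ when $k$ is large.
\end{lemma}

\begin{proof}
Fix $\ell\ge2$ and $J=[j]$ with $j>d/2$. For $i\in J$, put $\tau_i=\Lambda(J)-\Lambda(J\setminus i)\ge0$. Choose a unit vector $s$ in the span of the $S(x_i)$, $i\in J$, with
\[
\sum_{i\in J}|s(x_i)|^2=e^{-k\Lambda(J)}.
\]
Let $u=\frac1k\log|s|^2$. This single function controls all the $\tau_i$, through the inequalities
\begin{equation}\label{eq:two}
u\le\max\{\phi_{J\setminus i},-\tau_i\}+\tfrac{\log4}k,\qquad\tau_i\le h_i(J)+\tfrac{\log5}k.
\end{equation}

To prove the first, write $s=s'+s''$ orthogonally, where $s'$ vanishes at $x_l$ for $l\in J\setminus i$ and $s''$ is in the span of those $S(x_l)$. Then
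\[
e^{-k\Lambda(J\setminus i)}\|s''\|^2\le\sum_{l\in J\setminus i}|s(x_l)|^2\le e^{-k\Lambda(J)}.
\]
So $|s|\le e^{k\phi_{J\setminus i}/2}+e^{-k\tau_i/2}$, as required.

For the second, let $v=\sum_{l\in J}c_lS(x_l)$. We have $|c_i|\le e^{kh_i(J)/2}\|v\|$, and therefore $\|v-c_iS(x_i)\|\le2e^{kh_i(J)/2}\|v\|$. This gives
\[
\sum_l|c_l|^2\le e^{kh_i(J)}\big(1+4e^{k\Lambda(J\setminus i)}\big)\|v\|^2,
\]
which completes the proof of \eqref{eq:two}.

For integers $t\ge0$, let $\phi^t=\max\{\phi_{J\setminus i},-t\}$, and define
\[
\rho_i=\frac1\ell\log\sum_{t\ge0}e^{-t}e^{\ell(\cA_\ell\phi^t-\phi^t)(x_i)}\ge0.
\]
The functions $\phi^t$ do not depend on $x_i$. By symmetry, \eqref{eq:cond} and \eqref{eq:dem}, we have $\EE\rho_i\le e_j/\ell+C_\ell$.

Now take $t=\lfloor\tau_i\rfloor$. By \eqref{eq:two}, $u\le\phi^t+1$ and $\phi^t(x_i)\le1-t$. Since $\cA_\ell$ is increasing,
\[
\cA_\ell u(x_i)\le\cA_\ell\phi^t(x_i)+1\le\phi^t(x_i)+\rho_i+\frac t\ell+1\le-\frac t2+\rho_i+2.
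\]
As $\tau_i\le\Lambda$, we conclude that
\[
\tau_i\le2\min\{-\cA_\ell u(x_i),\Lambda\}+2\rho_i+5.
\]
Sum over $i\in J$, apply Lemma~\ref{lem:net}, and take expectations. We have $\EE W_j\le jb+\log2$ by \eqref{eq:entropy}, and $\EE\Lambda\le Cjb$ by \eqref{eq:crude}. All the $\tau_i$ have the same mean. Dividing by $j$, we obtain
\[
\EE\Lambda([j])-\EE\Lambda([j-1])\le C_\ell b+2e_j/\ell.
\]
Summing over $m<j\le d$ gives $\EE\Lambda\le\EE\Lambda([m])+(C_\ell\eta+2/\ell)db$. Choose $\ell$ large and then $\eta$ small, so that $C_\ell\eta+2/\ell\le\eps/3$. Lemma~\ref{lem:bulk} gives $\EE\Lambda([m])\le Tb+\eps db/3$, and $T\le\eps d/3$ for large $k$.
\end{proof}

\subsection{The remaining points}

\begin{lemma}\label{lem:tail}
For every $\eps>0$ there is $\eta>0$ such that $\EE\big(H-H([m])\big)\le\eps db$ for large $k$.
\end{lemma}

\begin{proof}
Let $\rho_j'=(\cA_\ell\phi_{[j-1]}-\phi_{[j-1]})(x_j)\ge0$. As before, $\EE\rho_j'\le e_j/\ell+C_\ell$. The function $u=\phi_{[d-1]}$ lies below every $\phi_{[j-1]}$. Hence
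\[
h_j([j])\le\min\{-\cA_\ell u(x_j),\Lambda\}+\rho_j'.
\]
Sum over $j>m$, and apply Lemma~\ref{lem:net} to the last $d-m$ points. Their joint law has entropy at most $\eta db$, so
\[
\EE\big(H-H([m])\big)\le C_\ell(\eta db+1+\EE\Lambda)+db/\ell.
\]
Choose $\ell$ large, then $\eta$ small, and finally use Lemma~\ref{lem:least}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trunc}]
Apply Lemma~\ref{lem:tail} and then Lemma~\ref{lem:bulk}, both with $\eps/7$. Let $T\ge1$ be at least three times the constant from Lemma~\ref{lem:bulk}.

Suppose that the symmetric set $A=\{H>H_{Tb}+\eps db\}$ has measure greater than $e^{-db}$. Then $P=\nu^{\otimes d}(\,\cdot\,|A)$ has entropy at most $db$. By Markov's inequality, some $x\in A$ satisfies
\[
M_*\le Tb,\qquad U+H-H([m])\le\tfrac67\eps db.
\]
Fischer's determinant inequality gives $H_{Tb}([m])\le H_{Tb}+\frac dk\log2$. So $H\le H_{Tb}+\eps db$ at $x$ when $k$ is large. This contradicts $x\in A$.
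\end{proof}

\section{Uniform quantization of the pluricomplex energy}\label{sec:quant}

In this section $\mu$ has finite entropy and $b=1+\Ent(\mu)$.

\subsection{An upper bound for a determinantal process}

The proof below uses balanced metrics \cite{Do09} and adapts a convexity argument from \cite[\S7]{BBGZ13}.

\begin{proposition}\label{prop:upper}
Fix $\eps>0$. For large $k$ and every $\mu$, there is a symmetric probability measure $Q$ on $X^d$ with
\[
\int H\,dQ\le d\,(E(\mu)+\eps b),
\]
whose $p$-point marginal is at most $\prod_{i<p}(1-i/d)^{-1}\mu^{\otimes p}$ for each $p\le d$.
\end{proposition}

\begin{proof}
For $g\in GL(R_k)$, put $u_g=\frac1k\log\|gS\|^2$ and
\[
\Psi(g)=\frac1{kd}\log|\det g|^2-\int u_g\,d\mu.
\]
This function is invariant under scaling. If $g$ has operator norm one, then $-1\le\sup u_g\le0$, so $-\int u_g\,d\mu\le C_1b$ by \eqref{eq:skoda}. Hence $\Psi$ attains its maximum at some $g$, which we may take positive Hermitian of norm one.

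Put $v=gS/\|gS\|$. The first variation of $\Psi$ gives $\int\pr_{\mathbb Cv}d\mu=d^{-1}\mathrm{Id}$. In other words, the components of $\sqrt d\,v$ are orthonormal in $L^2(\mu)$. Thus
\[
Q=\frac{d^d}{d!}\,|\det(v(y_1),\dots,v(y_d))|^2\,\mu^{\otimes d}
\]
is a probability measure. Its $p$-point marginal has density $\frac{(d-p)!}{d!}d^p\det\langle v(y_i),v(y_j)\rangle$, and Hadamard's inequality gives the stated bound. The entropy of $Q$ relative to $\mu^{\otimes d}$ is nonnegative, so $\int\log|\det v|^2dQ\ge-d$. This reads
\[
\int H\,dQ\le d\,(\Psi(g)+1/k).
\]

It remains to compare $\Psi(g)$ with $E(\mu)$. Write $u_g=\frac1k\log\sum e^{k\lambda_i}|s_i|^2$, with $(s_i)$ orthonormal and $\max\lambda_i=0$. Then $\Psi(g)=\bar\lambda-\int u_g\,d\mu$, where $\bar\lambda$ is the mean of the $\lambda_i$. If $\bar\lambda<-C_1b$, then $\Psi(g)\le0\le E(\mu)$ and we are done.

Otherwise, the span $W$ of the $s_i$ with $\lambda_i\ge-Tb$ has codimension at most $C_1d/T$. By Corollary~\ref{cor:codim} and \eqref{eq:entropy}, we can fix $T=T(\eps)$ so that $-\int\phi_W\,d\mu\le\eps b/2$. Set
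\[
\lambda_i'=\max\{\lambda_i,-Tb\},\qquad u_t=\tfrac1k\log\sum_ie^{kt\lambda_i'}|s_i|^2.
\]
Since $u_g\ge\phi_W-Tb$, we have
\[
u_1\le\max\{u_g,-Tb\}+\tfrac{\log2}k\le u_g-\phi_W+\tfrac{\log2}k.
\]
The path $u_t$ is a subgeodesic, so $I_\omega(u_t)$ is convex. By \eqref{eq:S} and Lemma~\ref{lem:norms}(ii),
\[
I_\omega(u_1)\ge I_\omega(u_0)+\frac1V\int\dot u_0\,\omega_{u_0}^n\ge\sum_i\lambda_i'\langle\Pi s_i,s_i\rangle-\frac{CTb}k\ge\bar\lambda-o(1)Tb.
\]
Therefore $\Psi(g)\le I_\omega(u_1)-\int u_1\,d\mu+\eps b/2+o(1)Tb$. The first two terms add up to at most $E(\mu)$.
\end{proof}

\subsection{A pointwise lower bound}

Positivity of direct images is used here in the same way as in \cite{Zh24,Be21a}. The truncation of the potential is what allows us to work with Lemma~\ref{lem:norms}(iii) in place of uniform Bergman kernel asymptotics.

\begin{proposition}\label{prop:lower}
For every $\eps>0$ there are $\ell$ and $\tau>0$ such that, for large $k$, all $N\ge d$ and all $\mu$,
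\[
\|\mu_x-\mu\|_\ell\le\tau\quad\Longrightarrow\quad E_k(x)\ge E(\mu)-\eps b.
\]
\end{proposition}

\begin{proof}
Let $u\le0$ be a bounded $\omega$-psh function, and let $u_t$, $t\in[0,1]$, be the bounded geodesic from $0$ to $u$ (see \cite[\S4]{BBEGZ19} and \cite{Da17}). It is convex in $t$, and satisfies $t\inf u\le u_t\le0$ and $I_\omega(u_t)=tI_\omega(u)$. Concavity of $I_\omega$ gives $I_\omega(u_t)\le\int u_t\,d\mu_0$. Letting $t\to0$, we find
\begin{equation}\label{eq:udot}
I_\omega(u)\le\int\dot u_0\,d\mu_0.
\end{equation}

We may assume $\eps<1$. Choose $u$ with $\sup u=0$ and $I_\omega(u)-\int u\,d\mu\ge E(\mu)-\eps/4$. By \eqref{eq:skoda}, $I_\omega(u)\ge-Cb$. By Kiselman's minimum principle, $v=\inf_t(u_t+tTb)$ is $\omega$-psh. It satisfies $v\le\min\{0,u+Tb\}$, and it vanishes where $\dot u_0\ge-Tb$. So \eqref{eq:udot} gives $\mu_0\{v<0\}\le C/T$.

By Lemma~\ref{lem:DK} and \eqref{eq:entropy}, we can fix $T=T(\eps)\ge1$ so that $-\int v\,d\mu\le\eps b/4$. Since $\max\{u,-Tb\}\le u-v$, replacing $u$ by this maximum achieves
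\begin{equation}\label{eq:goodu}
-Tb\le u\le0,\qquad I_\omega(u)-\int u\,d\mu\ge E(\mu)-\eps b/2.
\end{equation}
From now on $u_t$ is the geodesic to this new $u$. In particular $|\dot u_0|\le Tb$.

Let $\theta$ be the curvature of the metric on $K_X+\Delta$ defining $\nu$. Fix $c_0\ge0$ with $\theta\le c_0\omega$, and put $k'=k-c_0$. Let $A_t$ be the Gram matrix, in $L^2(e^{-k'u_t}\nu)$, of an $L^2(\nu)$-orthonormal basis of $R_k$. We claim that $-\log\det A_t$ is convex.

Write $K_Y=\pi^*(K_X+\Delta)+D$. As in \cite[Lemma~5.1]{DZ26}, the divisor $\lceil D\rceil$ is effective and exceptional. So $R_k=H^0(Y,K_Y+L'')$ for the line bundle
\[
L''=\pi^*(kL-K_X-\Delta)+\lceil D\rceil-D.
\]
Our norms are the $L^2$ norms of a family of singular metrics on $L''$ with trivial multiplier ideals. The total curvature of this family is $k'(\omega+dd^cu_t)+(c_0\omega-\theta)+[\lceil D\rceil-D]\ge0$. By \cite{BP08,PT18}, the direct image and its determinant are positively curved. This proves the claim.

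Convexity, Lemma~\ref{lem:norms}(iii) and \eqref{eq:udot} now give
\[
-\frac1{kd}\log\det A_1\ge\frac{k'}k\int\dot u_0\,\frac{\mathcal B_0\,d\nu}d\ge I_\omega(u)-o(1)Tb.
\]
Let $\mathcal B_1$ be the Bergman function of $L^2(e^{-k'u}\nu)$, and let $\phi=\frac1k\log\mathcal B_1$. By Lemma~\ref{lem:norms}(i), $|\phi|\le2Tb$ for large $k$. Since $\int e^{k\phi-k'u}d\nu=d$, inequality \eqref{eq:entropy} gives $\int\phi\,d\mu\le\int u\,d\mu+o(1)Tb$.

Hadamard's inequality, averaged over the subsets in \eqref{eq:Ek}, yields
\[
E_k(x)\ge-\frac1{kd}\log\det A_1-\int\phi\,d\mu_x-o(1).
\]
Combining these estimates with Lemma~\ref{lem:VC}(i) and \eqref{eq:goodu}, we get
\[
E_k(x)\ge E(\mu)-\big(\eps/2+\eps_\ell+2C_\ell T\tau+o(1)T\big)b.
\]
Choose $\ell$ large and then $\tau$ small.
\end{proof}

\section{Comparison of energies on klt pairs}\label{sec:compare}

We return to an arbitrary metric on $L$ with K\"ahler curvature, and assume $d\le N\le Cd$. We may take $\dist(\alpha,\beta)=\sum_j2^{-j}|\int f_j\,d(\alpha-\beta)|$, where $(f_j)$ is dense in the unit ball of $C^0(X)$. Put $p=\lfloor\sqrt N\rfloor$.

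\begin{proposition}\label{prop:main}
Fix $\eps>0$, and let $k$ be large. Let $P$ be a symmetric probability measure on $X^N$ with $\Ent(P)\le Nb$, where $b\ge1$. Let $\bar\mu=\alpha_{p+1}$ be the conditional law of $x_{p+1}$ given $z=(x_1,\dots,x_p)$. Then, with probability at least $1-\eps$,
\[
\dist(\mu_x,\bar\mu)\le\eps\qquad\text{and}\qquad|E_k(x)-E(\bar\mu)|\le\eps b.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:ej}, $\EE(1+\Ent\bar\mu)\le3b$. All the $o(1)$ terms below are uniform in $P$ and $b$.

\medskip\noindent\emph{Step 1: the conditional laws are close to each other.}
Let $z'$ consist of the last $p$ coordinates of $x$. For $p<j\le N-p$, symmetry gives
\[
\alpha_j-\mu_z=\EE(\mu_{z'}-\mu_z\mid x_1,\dots,x_{j-1}).
\]
Also, the empirical measure of $(x_{p+1},\dots,x_N)$ is the average of the empirical measures of its $p$-element subsets. So Lemma~\ref{lem:VC}(ii) gives, for each fixed $\ell$,
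\begin{equation}\label{eq:close}
\EE\|\alpha_j-\bar\mu\|_\ell=o(1)\quad(p<j\le N-p),\qquad\EE\|\mu_x-\bar\mu\|_\ell=o(1).
\end{equation}
The same argument, applied to each $f_j$, gives $\EE\dist(\mu_x,\bar\mu)=o(1)$.

\medskip\noindent\emph{Step 2: reduction to the reference metric.}
Multiplying the metric by $e^{-w}$ adds $\int w\,d\mu-I_\omega(w)$ to $E(\mu)$. It adds $\int w\,d\mu_x+\frac1{kd}\log\det A$ to $E_k(x)$, where $A$ is the Gram matrix of the old basis in the new $L^2$ norm. By Berman--Boucksom \cite{BB10}, $\frac1{kd}\log\det A\to-I_\omega(w)$. Their theorem applies on $Y$, since the proof of Lemma~\ref{lem:norms}(i) shows that $\nu$ is a Bernstein--Markov measure for both metrics. In view of Step 1, we may therefore use the metric and the bases of the preceding sections.

\medskip\noindent\emph{Step 3: the lower bound.}
Apply Proposition~\ref{prop:lower} with a sufficiently small parameter. Together with \eqref{eq:close} and Markov's inequality for $1+\Ent\bar\mu$, it gives $E_k(x)\ge E(\bar\mu)-\eps b$ with probability at least $1-\eps/4$.

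\medskip\noindent\emph{Step 4: truncation.}
Let $E_k^M(x)$ be the average of $d^{-1}H_M(x_J)$ over the subsets $J$ of size $d$. By Skoda's estimate, each $h_j([j])$ is bounded in $L^2(\nu^{\otimes d})$, so $\|H\|_{L^2}\le Cd$. Apply Proposition~\ref{prop:trunc} with parameters $\eps'$ and $b'$, and call the resulting constant $T'$. The Cauchy--Schwarz inequality gives
\[
\int(H-H_{T'b'}-\eps'db')_+\,d\nu^{\otimes d}\le Cde^{-db'/2}.
\]
Averaging over $J$, we obtain
\[
\nu^{\otimes N}\{E_k>E_k^{T'b'}+2\eps'b'\}\le(C/\eps')e^{-db'/2}.
\]
Take $b'=Rb$ and $\eps'=\eps/(4R)$, with $R=R(\eps)$ large. By the second inequality of \eqref{eq:entropy}, there is $T=T(\eps)$ such that
\begin{equation}\label{eq:step4}
P\{E_k>E_k^M+\eps b/2\}\le\eps/4,\qquad M:=Tb.
\end{equation}

\medskip\noindent\emph{Step 5: replacement.}
Fix a subset $J$ of size $d$, and condition on $z$. Let $Q$ be the measure given by Proposition~\ref{prop:upper} for $\bar\mu$, with a small parameter $\eps''$. Let $y=(y_j)_{j\in J}$ have law $Q$ and be independent of $x$.

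Replace the $y_j$ by the $x_j$ in increasing order. The operator $\sum S(x_j)S(x_j)^*$ on $R_k$ has the same spectrum as the Gram matrix. So the formula for a rank one change of a determinant gives
\[
H_M(x_J)-H_M(y)=\sum_{j\in J}\big(\psi_j(y_j)-\psi_j(x_j)\big),
\]
where
\begin{gather*}
\psi_j=\tfrac1k\log\big(e^{-kM}+\langle(1+e^{kM}Z_j)^{-1}S,S\rangle\big),\\
Z_j=\sum_{i\in J,\,i<j}S(x_i)S(x_i)^*+\sum_{i\in J,\,i>j}S(y_i)S(y_i)^*.
\end{gather*}
Each $\psi_j$ is $\omega$-psh, and $|\psi_j|\le M$. Discard the first $p$ and the last $p$ elements of $J$, at a cost of at most $4pM$. The remaining indices satisfy $p<j\le N-p$.

Let $\beta_j$ be the conditional law of $y_j$ given $(y_i)_{i>j}$. It is the conditional expectation of the empirical measure of the first $p$ coordinates of $y$. Since $p^2\le Cd$, the law of these coordinates is at most $C\bar\mu^{\otimes p}$. Lemma~\ref{lem:VC}(ii) therefore gives $\EE\|\beta_j-\bar\mu\|_\ell=o(1)$.

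The terms $\psi_j(x_j)-\int\psi_j\,d\alpha_j$ are martingale differences when $y$ is fixed. The terms $\psi_j(y_j)-\int\psi_j\,d\beta_j$ are reverse martingale differences when $x$ is fixed. Each of the two sums thus has $L^2$ norm at most $2M\sqrt d$. By Lemma~\ref{lem:VC}(i), what remains satisfies
\[
\int\psi_j\,d(\beta_j-\alpha_j)\le C_\ell M\|\alpha_j-\beta_j\|_\ell+\eps_\ell(1+\Ent\alpha_j).
\]

Average over $y$ using Jensen's inequality, and recall that
\[
\int H_M\,dQ\le\int H\,dQ\le d\big(E(\bar\mu)+\eps''(1+\Ent\bar\mu)\big).
\]
The resulting estimate no longer involves $Q$, and we integrate it over $z$. By \eqref{eq:close} and $\sum e_j\le Nb$, we get
\[
\EE\big(d^{-1}H_M(x_J)-E(\bar\mu)\big)_+\le\big(C\eps_\ell+3\eps''+o(1)C_\ell T\big)b.
\]
Averaging over $J$ gives the same bound for $\EE(E_k^M-E(\bar\mu))_+$. For $\ell$ large, $\eps''$ small and $k$ large, the right side is at most $\eps^2b/8$. Markov's inequality and \eqref{eq:step4} then give $E_k(x)\le E(\bar\mu)+\eps b$ with probability at least $1-\eps/2$. Together with Steps 1 and 3, this finishes the proof.
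\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
We may assume $\eps<1$. The measure $\bar\mu$ does not depend on the polarization. So Proposition~\ref{prop:main}, with $1+b$ in place of $b$, applies to $L_1,\dots,L_r$ simultaneously. For large $k$, it shows that $x$ is an $(\eps,b)$-sample of $\bar\mu$ with probability at least $1-\eps/4$, whenever $P$ is symmetric and $\Ent(P)\le Nb$.

For (i), replace $A$ by the union of its permutations, and take $P=\nu^{\otimes N}(\,\cdot\,|A)$. By \eqref{eq:ej}, $\EE\Ent\bar\mu\le Nb/(N-p)$. So for large $k$ we have $\Ent\bar\mu\le(1+\eps)b$ with probability at least $\eps/3$. The two events intersect.

For (ii), take $P=\mu^{\otimes N}$. Then $\bar\mu=\mu$, and the second inequality of \eqref{eq:entropy} gives the bound.
\end{proof}

\section{Free energies and moment maps}\label{sec:free}

\subsection{Large deviations for signed sums of energies}

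Given real numbers $c_1,\dots,c_r$, set
\[
\Phi=\sum_ac_aE_a,\qquad\Phi_k=\sum_ac_aE_{k,a},\qquad F=\Ent+\Phi,\qquad\Omega_k=e^{-N\Phi_k}\nu^{\otimes N}.
\]
We put $F=\infty$ where $\Ent=\infty$. We call $F$ \emph{coercive} on a set if $F\ge c\Ent-C$ there, for some $c>0$. Note that $F$ is lower semicontinuous on each compact set $\{\Ent\le b\}$.

\begin{proposition}\label{prop:ldp}
If $\cU\subset\cP(X)$ is open, then
\[
\liminf_k\tfrac1N\log\Omega_k\{\mu_x\in\cU\}\ge-\inf_\cU F.
\]
If $\cC$ is closed and $F$ is coercive on a neighborhood of $\cC$, then
\[
\limsup_k\tfrac1N\log\Omega_k\{\mu_x\in\cC\}\le-\inf_\cC F.
\]
\end{proposition}

\begin{proof}
The first inequality is immediate from Theorem~\ref{thm:compare}(ii). For the second, let
\[
A_j=\{\mu_x\in\cC,\ j\le-N\Phi_k<j+1\},\qquad\nu^{\otimes N}(A_j)=e^{-Nb_j},\qquad j\in\mathbb Z.
\]
Fix a small $\eps>0$, and let $k$ be large. If $b_j<\infty$, Theorem~\ref{thm:compare}(i) provides $\mu$ in the closed $\eps$-neighborhood $\cC_\eps$ of $\cC$, with
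\[
\Ent\mu\le(1+\eps)b_j,\qquad|j/N+\Phi(\mu)|\le\eps(1+b_j).
\]
It follows that $|j|\le CN(1+b_j)$, and that
\[
b_j-j/N\ge\inf_{\cC_\eps}(F-3\eps\Ent)+\eps b_j-\eps.
\]
The first of these gives $\sum_je^{-N\eps b_j}=O(N)$. Summing $e^{j+1-Nb_j}$ over $j$, we find that the upper limit is at most $\eps-\inf_{\cC_\eps}(F-3\eps\Ent)$. By coercivity, compactness and lower semicontinuity, this tends to $-\inf_\cC F$ as $\eps\to0$.
\end{proof}

\subsection{Thresholds on the semistable locus}

For the rest of this section, write $L=L_1$, $\omega=\omega_1$, $E=E_1$ and $E_k=E_{k,1}$. We assume that the $c_a$ are rational, that
\begin{equation}\label{eq:assume}
\sum_ac_aL_a=K_X+\Delta,\qquad|\Phi|\le C(1+E),
\end{equation}
and that $\nu$ is adapted to the induced metric on $K_X+\Delta$. Put $B_k=-\sum c_aD_k(L_a)$. The measure $e^{\sigma NE_k}\Omega_k$ is finite near a point exactly when $(X^N,\Delta_N+B_k+\sigma D_k(L))$ is klt there.

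Let $G\subset\Aut(X,\Delta)$ be a connected reductive linear algebraic group preserving each $L_a$. Assume that the curvature forms $\omega_a$ are invariant under a maximal compact subgroup $\sK$. Define $w_g$ by
\[
g^*\omega=\omega+dd^cw_g,\qquad I_\omega(w_g)=0.
\]
Then $w_{gg'}=w_g\circ g'+w_{g'}$, and $w_g=0$ for $g\in\sK$. The substitution $u\mapsto u\circ g+w_g$ in the definition of $E$ gives
\begin{equation}\label{eq:Eg}
E(g_*\mu)=E(\mu)+\int w_g\,d\mu.
\end{equation}
For $\xi\in\mathfrak k$, the normalized moment map satisfies $\frac d{dt}w_{e^{it\xi}}(x)=\bm_\xi(e^{it\xi}x)$. This quantity increases with $t$, strictly so for almost every $x$ if $\xi\ne0$. By Kempf--Ness theory \cite{KN79}, a point of $X^N$ is semistable exactly when the closure of its orbit meets $\{\mu_x\in\cP_0\}$.

Fix a $\sK$-invariant Euclidean norm on $\mathfrak k$. For $\rho>0$ set
\[
\chi_\rho(\mu)=\min_{|\xi|=1}\int\bm_\xi(e^{i\rho\xi}x)\,d\mu(x).
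\]
(If $G$ is trivial, put $\chi_\rho=1$.) This function is continuous and concave. It is nonnegative on $\cP_0$, and positive at every $\mu\in\cP_0$ of finite entropy. The measure $\mu_0$ is one of these, by \cite[Lemma~4.1]{DZ26}. For log Fano manifolds, part (ii) of the next lemma is essentially in \cite{ABS25}.

\begin{lemma}\label{lem:moment}
\begin{enumerate}
\item[(i)] If $\chi_\rho(\mu)>0$, then $(e^{i\xi})_*\mu\in\cP_0$ for some $|\xi|<\rho$.
\item[(ii)] If $\Ent\mu<\infty$, the orbit $G\mu$ meets $\cP_0$ in a single $\sK$-orbit, and $E|_{G\mu}$ is minimal there. If $\mu$ is fixed by a maximal compact subgroup of $G$, this intersection is a point.
\item[(iii)] If $F-\sigma'E$ is bounded below on $\cP_0$ and $\sigma<\sigma'$, then $F-\sigma E$ is coercive on a neighborhood of $\cP_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\xi\mapsto\int w_{e^{i\xi}}d\mu$ has an interior minimum on the ball of radius $\rho$. Since $G=\sK\exp(i\mathfrak k)$, this gives a critical point of $g\mapsto\int w_g\,d\mu$. By the cocycle identity, $g$ is critical exactly when $g_*\mu\in\cP_0$.

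(ii) Fix $\xi\ne0$, and diagonalize it in an equivariant projective embedding. We see that $\lim_{t\to\infty}w_{e^{it\xi}}(x)/t$ takes one and the same value for almost all $x$. By convexity in $t$, this value is at least $\max\bm_\xi>0$. Monotone convergence and compactness of the unit sphere give $\chi_\rho(\mu)>0$ for large $\rho$. So by (i) we may assume $\mu\in\cP_0$.

Then $\int w_g\,d\mu\ge0$ by convexity, and \eqref{eq:Eg} shows that $E$ is minimal at $\mu$. Since $\chi_\rho(\mu)>0$ for every $\rho$, we have $g_*\mu\in\cP_0$ only for $g\in\sK$. In particular the stabilizer of $\mu$ lies in $\sK$. If it contains a maximal compact subgroup, it equals $\sK$.

(iii) On $\cP_0$ we have $F-\sigma E\ge(\sigma'-\sigma)E-C$. By \eqref{eq:assume}, also $F-\sigma E\ge\Ent-C(1+E)$. A convex combination of these gives $c\in(0,1)$ with
\[
(1-c)\Ent+\Phi-\sigma E\ge-C\quad\text{on }\cP_0.
\]
The linear map $\xi\mapsto\int\bm_\xi\,\bm\,d\mu_0$ is invertible. Fix $\eps>0$. If $\int\bm\,d\mu$ is small enough, there is thus $\xi$ with $|\bm_\xi|\le1$ such that
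\[
\mu'=(1-\eps)\mu+\eps(1+\bm_\xi)\mu_0\in\cP_0.
\]
We have $\Ent\mu'\le\Ent\mu+C$. By \eqref{eq:mix}, $(F-\sigma E)(\mu)\ge(c-C\eps)\Ent\mu-C$. Take $\eps$ small.
\end{proof}

Define
\begin{align*}
\sigma_k&=\sup\{\sigma:(X^N,\Delta_N+B_k+\sigma D_k(L))\text{ is klt along }X^N_{ss}\},\\
\sigma(F)&=\sup\{\sigma:F-\sigma E\text{ is bounded below on }\cP_0\}.
\end{align*}

\begin{proposition}\label{prop:threshold}
We have $\lim_k\sigma_k=\sigma(F)$.
\end{proposition}

\begin{proof}
Let $\sigma<\sigma(F)$. By Lemma~\ref{lem:moment}(iii) and Proposition~\ref{prop:ldp}, for large $k$ the measure $e^{\sigma NE_k}\Omega_k$ is finite on a neighborhood of $\{\mu_x\in\cP_0\}$. The corresponding non-klt locus is closed and $G$-invariant, and it misses this set. So it misses $X^N_{ss}$. Hence $\liminf\sigma_k\ge\sigma(F)$.

Now let $\sigma<\limsup\sigma_k$, and fix $\eps\in(0,1)$. The set
\[
\mathcal K=\{x\in X^N:\chi_1(\mu_x)\ge\eps\chi_1(\mu_0)/2\}
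\]
is compact, and it lies in $X^N_{ss}$ by Lemma~\ref{lem:moment}(i). For $\mu\in\cP_0$ of finite entropy, put $\mu'=(1-\eps)\mu+\eps\mu_0$. Then $\chi_1(\mu')\ge\eps\chi_1(\mu_0)$. By uniform continuity there is $\eps'\le\eps$, independent of $\mu$ and $k$, such that $\dist(\mu_x,\mu')\le\eps'$ implies $x\in\mathcal K$.

Fix a single $k$ with $\sigma<\sigma_k$, large enough for Theorem~\ref{thm:compare} to hold with $\eps'$. Part (ii) of that theorem for $\mu'$, together with \eqref{eq:mix}, gives
\[
\infty>\frac1N\log\int_{\mathcal K}e^{\sigma NE_k}d\Omega_k\ge-F(\mu)+\sigma E(\mu)-C\eps(1+\Ent\mu)
\]
for all such $\mu$. Since $\Ent\le F+C(1+E)$, the function $(1+C\eps)F-(\sigma-C'\eps)E$ is bounded below on $\cP_0$. Letting $\eps\to0$, we obtain $\sigma\le\sigma(F)$.
\end{proof}

\subsection{Large deviations on the zero level of the moment map}

Let $X^N_\circ$ be the complement, in $X_{\rm reg}^N$, of the supports of $\Delta_N$ and the $D_k(L_a)$. On this set $\Omega_k$ is a smooth volume form. Let $\mathcal Z_k\subset X^N_\circ$ be the set where $\bm_N(x)=\int\bm\,d\mu_x$ vanishes and is a submersion. We define $\Omega_k^0$ to be the Gelfand--Leray measure $\Omega_k/d\bm_N$ on $\mathcal Z_k$, extended by zero.

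\begin{proposition}\label{prop:slice}
Suppose that $\sigma(F)>0$. Then both inequalities of Proposition~\ref{prop:ldp} hold for $\Omega_k^0$, for all relatively open $\cU\subset\cP_0$ and all closed $\cC\subset\cP_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:moment}(iii), $F$ is coercive near $\cP_0$. This settles the case of trivial $G$, so let $l=\dim\mathfrak k>0$.

For $\zeta\in\mathfrak g$, put $\Xi_x(\zeta)=\frac1N\sum_i|\zeta_X(x_i)|^2_\omega$. This is a Hermitian form on $\mathfrak g$. Up to fixed constants, its real part on $\mathfrak k$ is the derivative of $\bm_N$ in the directions $i\mathfrak k$, and its imaginary part is $\langle\bm_N,[\cdot,\cdot]\rangle$. The imaginary part vanishes on $\mathcal Z_k$. We have $\det\Xi\le C$. For $g$ in a compact set, $\det\Xi_{gx}$ and $\det\Xi_x$ are comparable, uniformly in $N$.

We claim that for each $q>0$ and all large $N$,
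\begin{equation}\label{eq:negmom}
\int(\det\Xi)^{-q}d\nu^{\otimes N}\le C_qN^{lq}.
\end{equation}
To prove this we may replace $\omega$ by a Fubini--Study form. No nonzero element of $\mathfrak g$ vanishes at $l$ general points. So for $N=l$, $\det\Xi$ pulls back to a nonzero real analytic function $f\ge0$ on $Y^l$. Some negative power of $f$ is then $\nu^{\otimes l}$-integrable. For large $N$, $\det\Xi_x\ge N^{-l}f(x_J)$ for every block $J$ of $l$ indices. Taking the geometric mean over sufficiently many disjoint blocks proves \eqref{eq:negmom}.

By \eqref{eq:assume} and the invariance of $\Delta_N+B_k$, the ratio $g^*\Omega_k/\Omega_k$ is constant. For $g=e^{i\xi}$ with $|\xi|\le1$, its logarithm is $O(N|\xi|)$. Indeed, $\log(g^*\nu/\nu)=O(|\xi|)$. Moreover $E_{k,a}\circ g-E_{k,a}$ has oscillation $O(|\xi|)$, and the two functions have the same minimum.

The map $(\xi,x)\mapsto e^{i\xi}x$ is injective on $\mathfrak k\times\mathcal Z_k$, by strict convexity and the Cartan decomposition. It pulls $\Omega_k$ back to
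\[
j(\xi)\,\frac{(e^{i\xi})^*\Omega_k}{\Omega_k}\,\det\Xi_x\;d\xi\otimes\Omega_k^0,
\]
where $j>0$ is continuous and independent of $k$. To see this, translate by $e^{-i\xi}$ and note that the directions in $\mathfrak k$ are tangent to $\mathcal Z_k$. For a Borel set $A\subset\mathcal Z_k$ and $0<\rho\le1$, put $A^\rho=\{e^{i\xi}x:|\xi|<\rho,\ x\in A\}$. We have shown that
\begin{equation}\label{eq:thicken}
\Omega_k^0(A)=e^{O(\rho N)+O_\rho(1)}\int_{A^\rho}\frac{d\Omega_k}{\det\Xi}.
\end{equation}

For the upper bound, take $A=\{x\in\mathcal Z_k:\mu_x\in\cC\}$. Empirical measures of points of $A^\rho$ lie in the compact set $\cC^\rho=\{(e^{i\xi})_*\mu:|\xi|\le\rho,\ \mu\in\cC\}$. For $\rho$ small and $\lambda>1$ close to $1$, the functionals $\Ent+\lambda\Phi$ are uniformly coercive near $\cC^\rho$. H\"older's inequality, \eqref{eq:negmom} and Proposition~\ref{prop:ldp} give
\[
\limsup_k\tfrac1N\log\Omega_k^0(A)\le C\rho-\lambda^{-1}\inf_{\cC^\rho}(\Ent+\lambda\Phi).
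\]
As $\rho\to0$ and $\lambda\to1$, the right side tends to $-\inf_\cC F$, by compactness and lower semicontinuity.

For the lower bound, take $A=\{x\in\mathcal Z_k:\mu_x\in\cU\}$, and let $\mu\in\cU$ have finite entropy. Since $\chi_\rho(\mu)>0$, Lemma~\ref{lem:moment}(i) applies near $\mu$. So for small $\rho$ there is a neighborhood $\cU'$ of $\mu$ in $\cP(X)$ such that almost every $x$ with $\mu_x\in\cU'$ lies in $A^\rho$. By \eqref{eq:thicken} and Proposition~\ref{prop:ldp}, the lower limit is at least $-F(\mu)-C\rho$. Let $\rho\to0$.
\end{proof}

\section{Constant scalar curvature metrics}

Let $(X,L)$ be a polarized manifold with $G=\Aut_0(X,L)$ reductive and vanishing Futaki character. Fix $\sK$-invariant $\omega$ and $\nu$, and put $\theta=-\operatorname{Ric}\nu\in c_1(K_X)$. For $\mu=\omega_u^n/V$, the Chen--Tian formula reads
\[
\cM(\mu)=\Ent(\mu)+\frac1V\sum_{j=0}^{n-1}\int_Xu\,\theta\wedge\omega_u^j\wedge\omega^{n-1-j}-\frac{nK_X\cdot L^{n-1}}V\,I_\omega(u).
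\]
Let $E_{\omega+t\theta}$ be the pluricomplex energy of the K\"ahler form $\omega+t\theta$. Boucksom and Jonsson \cite[\S4]{BJ23} proved that $\cM-\Ent$ is the derivative of $E_{\omega+t\theta}$ at $t=0$, with a uniform H\"older estimate. Precisely, there are $C,\kappa>0$ such that
\begin{equation}\label{eq:BJ}
|\cM-\Ent|\le C(1+E),\qquad\Big|\frac{E_{\omega+t\theta}-E}t-(\cM-\Ent)\Big|\le Ct^\kappa(1+E)
\end{equation}
on measures of finite entropy, for all small $t>0$.

We apply Section~\ref{sec:free} with
\[
L_1=L,\qquad L_2=L+tK_X,\qquad c_1=-1/t,\qquad c_2=1/t.
\]
Condition \eqref{eq:assume} holds by \eqref{eq:BJ}. The objects $B_k$, $\sigma_k$ and $\Omega^0_k$ are the $B_{k,t}$, $\sigma_{k,t}$ and $\Omega^0_{k,t}$ of the introduction. The free energy $F_t=\Ent+(E_{\omega+t\theta}-E)/t$ satisfies
\begin{equation}\label{eq:Ft}
|F_t-\cM|\le Ct^\kappa(1+E).
\end{equation}

We use three known facts. The minimizers of $\cM$ among measures of finite entropy are exactly the cscK volume forms \cite{BB17,CC21}. If one exists, then $\sigma(X,L)>0$ \cite{BDL20}. In that case the minimizers form a single $G$-orbit \cite{BB17}, and each is fixed by a maximal compact subgroup, by the Matsushima--Lichnerowicz theorem.

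\begin{proof}[Proof of Theorem~\ref{thm:ytd}]
The functional $\cM$ is $G$-invariant, because the Futaki character vanishes. So by Lemma~\ref{lem:moment}(ii),
\begin{equation}\label{eq:slice}
\sigma(X,L)=\sup\{\sigma:\cM-\sigma E\text{ is bounded below on }\cP_0\}.
\end{equation}
Proposition~\ref{prop:threshold} gives $\lim_k\sigma_{k,t}=\sigma(F_t)$. By \eqref{eq:Ft}, this differs from $\sigma(X,L)$ by at most $Ct^\kappa$. This proves the formula.

If a cscK metric exists, then $\sigma(X,L)>0$, as recalled above. Conversely, suppose that $\sigma(X,L)>0$. By \eqref{eq:slice} and the first estimate of \eqref{eq:BJ}, we have $\cM\ge c\Ent-C$ on $\cP_0$. By \eqref{eq:Ft}, $\cM$ is lower semicontinuous on each set $\{\Ent\le b\}$. So $\cM$ attains its minimum on $\cP_0$. Every orbit of finite entropy meets $\cP_0$, so this is a global minimum. It is therefore a cscK volume form.
\end{proof}

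\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
By Lemma~\ref{lem:moment}(ii) and the facts above, $\cM$ has a unique minimizer $\mu_{\rm csc}$ on $\cP_0$. Since $\sigma(X,L)>0$, we have $\sigma(F_t)>0$ for small $t$. Proposition~\ref{prop:slice} gives
\[
-\tfrac1N\log\Omega^0_{k,t}(X^N)\to\inf_{\cP_0}F_t\in\mathbb R.
\]
In particular the mass is finite and positive for large $k$.

Let $\cC=\{\mu\in\cP_0:\dist(\mu,\mu_{\rm csc})\ge\eps\}$. The same proposition gives
\[
\limsup_k\tfrac1N\log P_{k,t}\{\mu_x\in\cC\}\le\inf_{\cP_0}F_t-\inf_\cC F_t.
\]
By \eqref{eq:Ft} and coercivity, $|F_t-\cM|\le Ct^\kappa(\cM+C)$ on $\cP_0$. So the right side tends to $\inf_{\cP_0}\cM-\inf_\cC\cM$ as $t\to0$. This limit is negative, because $\cM$ has compact sublevel sets in $\cP_0$ and its only minimizer lies outside $\cC$.
\end{proof}

\section{Gibbs polystability of log Fano pairs}

Let $(X,\Delta)$ be a log Fano pair with $G=\Aut_0(X,\Delta)$ reductive. We apply Section~\ref{sec:free} with $r=1$, $L=-(K_X+\Delta)$ and $c_1=-1$. Then $F=\Ent-E=\cM$ and $B_k=D_k(L)$.

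Here the known facts are as follows. The pair is K-polystable if and only if it has a KE metric \cite{Be16,Li22,LXZ22}. The KE volume forms are exactly the minimizers of $\cM$. If they exist, they form one $G$-orbit, and each is fixed by a maximal compact subgroup \cite[Theorem~4.8 and \S5]{BBEGZ19}. In that case the Ding functional is coercive modulo $G$ \cite[Theorem~2.2]{Da17}. Since $\cM$ dominates the Ding functional, this gives $\delta^A_{\rm PS}>1$.

\begin{proof}[Proof of Theorem~\ref{thm:fano}]
(i) If the Futaki character vanishes, then $\cM$ is $G$-invariant. As in \eqref{eq:slice}, $\delta^A_{\rm PS}=1+\sigma(F)$. Since $\gamma_k^{\rm PS}=1+\sigma_k$, the claim is Proposition~\ref{prop:threshold}.

(ii) Applying Proposition~\ref{prop:threshold} to the trivial group gives
\[
\lim_k\gamma_k=\sup\{\gamma>0:\Ent-\gamma E\text{ is bounded below}\}.
\]
By the definition of $E$ and the Gibbs variational principle,
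\[
\inf(\Ent-\gamma E)=-\sup_u\log\int e^{-\gamma(u-I_\omega(u))}d\nu.
\]
So $\lim\gamma_k$ is the analytic delta invariant. By \cite[Theorem~1.3]{DZ26}, this equals the valuative invariant $\delta(X,\Delta)$. Hence $\lim\gamma_k\ge1$ if and only if the pair is K-semistable \cite{FO18,BlJ20}.

Both conditions in (ii) thus imply K-semistability, and we may assume it. Then the Futaki character vanishes. By (i), it remains to see that $\delta^A_{\rm PS}>1$ is equivalent to the existence of a KE metric. One direction was recalled above. Conversely, if $\delta^A_{\rm PS}>1$, then $\cM$ is coercive on $\cP_0$ by Lemma~\ref{lem:moment}(iii), so it attains its minimum there. By Lemma~\ref{lem:moment}(ii) this is a global minimum, hence a KE volume form.

(iii) We have $\sigma(F)>0$ and $\inf_{\cP_0}\cM=\inf\cM$. Proposition~\ref{prop:slice} gives both the asymptotics of the total mass and the large deviation principle. The rate function has compact sublevel sets. By Lemma~\ref{lem:moment}(ii), it vanishes at exactly one point, the KE volume form in $\cP_0$. Convergence in probability follows.
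\end{proof}

\end{document}
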